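\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf{1}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[The iterated logarithm in the $T1$ theorem]{The sharp iterated
logarithm in the two weight $T1$ theorem for standard fractional singular
integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $0\leq\alpha<n$, every standard $\alpha$-fractional singular integral and
every pair of measures, we prove that the $A_2^\alpha$, testing and weak
boundedness constants control the two weight norm up to the factor
$(\log^*M\,\log\log^*M)^{1/2}$. No energy or other side condition is assumed.
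Here $\log^*$ is the iterated logarithm, and $M$ is the ratio of the truncation
radii or the number of point masses. Independently of any truncation, the same
constants control the operator from $L^{2,p}(\sigma)$ to $L^{2,q}(\omega)$
whenever $p<2<q$. For kernels of H\"older order less than $n-\alpha$, both the
factor and the range of Lorentz exponents are best possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We first fix the setting, and then quote the theorem whose side conditions are
our subject. Let $0\leq\alpha<n$, $0<\delta\leq1$ and $d=n-\alpha$. A
\emph{$\delta$-standard kernel} is a bounded Borel function $K$ on
$\mathbb{R}^n\times\mathbb{R}^n$ such that $|K(x,y)|\leq|x-y|^{-d}$ and
\begin{equation}\label{kernel}
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\leq\frac{|x-x'|^\delta}{|x-y|^{d+\delta}},
\qquad |x-x'|\leq\tfrac12|x-y|.
\end{equation}
The supremum of $K$ enters none of our estimates. They therefore apply
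uniformly to the smooth truncations of a singular kernel, and componentwise to
vectors such as the Riesz transform.

For locally finite positive Borel measures $\sigma,\omega$, put
$T_\sigma f=\int K(\cdot,y)f(y)\,d\sigma(y)$, and let $\fN$ be the norm of
$T_\sigma:L^2(\sigma)\to L^2(\omega)$. Cubes are half open with sides parallel
to the axes. Two cubes of equal side length are \emph{neighbours} if they are
disjoint and their closures meet. Define
\begin{align*}
A_2^\alpha&\equiv\sup_Q\frac{|Q|_\sigma|Q|_\omega}{\ell(Q)^{2d}},&
\mathcal{A}_2^\alpha&\equiv\sup_Q|Q|_\omega\int
\frac{d\sigma(y)}{(\ell(Q)+|y-c_Q|)^{2d}},\\
\fT^2&\equiv\sup_Q\frac{1}{|Q|_\sigma}\int_Q|T_\sigma\one_Q|^2d\omega,&
\mathcal{WBP}&\equiv\sup_{Q,Q'\text{ neighbours}}
\frac{|\langle T_\sigma\one_Q,\one_{Q'}\rangle_\omega|}
{\sqrt{|Q|_\sigma|Q'|_\omega}}.
\end{align*}
A star indicates that $(T,\sigma,\omega)$ is replaced by $(T^*,\omega,\sigma)$.
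Note that $A_2^\alpha\lesssim\mathcal{A}_2^\alpha$, and that finiteness of
$A_2^\alpha$ excludes common point masses.

\begin{theorem}[Sawyer, Shen and Uriarte-Tuero \cite{SaShUr1}]\label{side}
Suppose that $\sigma,\omega$ have no common point masses, and that the gradient
of $K$ also obeys standard size and H\"older estimates. Then, with weak
boundedness taken over adjacent cubes of comparable size,
\[
\fN\lesssim\sqrt{\mathcal{A}_2^\alpha+\mathcal{A}_2^{\alpha,*}}+\fT+\fT^*
+\mathcal{WBP}+\mathcal{E}_\alpha+\mathcal{E}_\alpha^*,
\]
where $\mathcal{E}_\alpha,\mathcal{E}_\alpha^*$ are the energy constants of the
pair of measures.
\end{theorem}

For strongly elliptic operators, all terms on the right except the energy
constants are dominated by $\fN$. The general $T1$ conjecture says that the
energy constants can be deleted. For the Hilbert transform this is the
conjecture of Nazarov, Treil and Volberg \cite{NTV2}, proved in \cite{LaSaShUr}
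and \cite{Lac}, and extended in \cite{Hyt2}. Those proofs recover the energy
constants from the testing constants by reversal of energy. Sawyer, Shen and
Uriarte-Tuero showed in \cite{SaShUr2} that reversal fails for the classical
operators in higher dimensions, and the energy conditions later turned out not
to be necessary \cite{SaShUr3}, \cite{Saw1}. The positive results for these
operators restrict the measures: they have uniformly full dimension in
\cite{LaWi}, they are doubling in \cite{AlSaUr}, and one of them lives on a
curve in the recent paper \cite{LiShSaWi}. For arbitrary measures and a kernel
supported in $R_0\leq|x-y|\leq R_1$, summing over scales gives
$\fN\lesssim\sqrt{A_2^\alpha}\log(2R_1/R_0)$. We know of no earlier bound in
this generality that improves on a power of this logarithm. The paper
\cite{AlSaUr} notes that no counterexample to the conjecture was known.

Our purpose is to determine exactly what is lost when the energy constants are
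deleted. Let $\log^*t$ be the number of times $\log_2$ must be applied to $t$ to
reach a value at most $1$. Thus $\log^*t\leq5$ for $t\leq2^{65536}$. Put
\[
\Psi(t)\equiv\sqrt{(2+\log^*t)\log(2+\log^*t)},\qquad
\fC\equiv\sqrt{A_2^\alpha}+\fT+\fT^*+\mathcal{WBP}.
\]
We write $\|f\|$, $\|g\|$ for the norms in $L^2(\sigma)$, $L^2(\omega)$. The
Lorentz norm $\|f\|_{2,1}\equiv\int_0^\infty f^*(t)t^{-1/2}dt\geq2\|f\|$ is
taken with respect to the same measure. Implicit constants depend only on
$n,\alpha,\delta$.

\begin{theorem}\label{main}
Let $K$ be any $\delta$-standard kernel and $\sigma,\omega$ any locally finite
positive Borel measures. For nonzero bounded $f,g$ with compact support,
\[
|\langle T_\sigma f,g\rangle_\omega|\lesssim\fC\,
\Psi\Big(\frac{\|f\|_{2,1}\|g\|_{2,1}}{\|f\|\,\|g\|}\Big)\|f\|\,\|g\|.
\]
If $K$ vanishes unless $R_0\leq|x-y|\leq R_1$, then
$\fN\lesssim\fC\,\Psi(R_1/R_0)$.
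\end{theorem}

\begin{corollary}\label{cor}
Let $K,\sigma,\omega$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If each measure consists of at most $M$ point masses, then
$\fN\lesssim\fC\,\Psi(M)$.
\item If $1\leq p<2<q\leq\infty$, then
$\|T_\sigma f\|_{L^{2,q}(\omega)}\leq C_{p,q}\,\fC\,\|f\|_{L^{2,p}(\sigma)}$,
where $C_{p,q}$ depends also on $n,\alpha,\delta$.
\end{enumerate}
\end{corollary}

The case $p=1$, $q=\infty$ is the restricted weak type inequality. It shows that
$\fC$ always controls the bilinear indicator/cube testing constant, which was
estimated under extra hypotheses on the measures in \cite{Saw2} and \cite{SaUr}.
The function $\Psi$ may look like an artefact of the proof, but it is the true
rate.

\begin{theorem}\label{sharp}
Suppose that $\delta<n-\alpha$. For every large $M$ there are a
$\delta$-standard kernel vanishing unless $1\leq|x-y|\leq M$, a probability
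measure $\sigma$ and a measure $\omega$, each consisting of at most $M$ point
masses, and a function $f$ with $|f|=1$, such that
\[
\mathcal{A}_2^\alpha+\mathcal{A}_2^{\alpha,*}+\fC\lesssim1
\qquad\text{and}\qquad\|T_\sigma f\|_{L^2(\omega)}\gtrsim\Psi(M).
\]
There are also a $\delta$-standard kernel and a pair of measures with
$\mathcal{A}_2^\alpha+\mathcal{A}_2^{\alpha,*}+\fC<\infty$ for which $T_\sigma$
is unbounded from $L^{2,1}(\sigma)$ to $L^2(\omega)$.
\end{theorem}

So for this class of kernels $\Psi$ is optimal in all three estimates in which
it appears. By duality, neither $p$ nor $q$ may equal $2$ in Corollary
\ref{cor}. In particular the hypotheses of the $T1$ conjecture do not imply even
the weak type $(2,2)$.

The key to Theorem \ref{main} is that the Haar coefficient of $T_\sigma\one_I$
on a cube $J$ settles down very quickly as $I$ grows. When $I$ lies $s$
generations above $J$, it can be replaced by the ancestor of $J$ of height about
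$\log s$. The ancestors of $J$ then fall into $\log^*$ many blocks, and on each
block the expansion of $f$ telescopes. The good cubes we use are those of
Nazarov, Treil and Volberg \cite{NTV1}, \cite{NTV2}, and we average over them as
Hyt\"onen does in \cite{Hyt1}. Our example borrows from \cite{LaSaUr} the idea
of placing point masses in the gaps of a Cantor set, and from \cite{SaShUr3} the
idea of fitting the kernel to the measures. Two lemmas that concern only
martingales are proved in the appendix.

\section{Control of the norm by the testing constants}

For $\beta\in(\{0,1\}^n)^{\mathbb{Z}}$ chosen uniformly at random, the cubes of
generation $k$ are
\[
\mathcal{D}_k\equiv\Big\{2^{-k}([0,1)^n+m)+\sum_{j>k}2^{-j}\beta_j:
m\in\mathbb{Z}^n\Big\}.
\]
Let $J^{(s)}$ be the ancestor of $J$ of side length $2^s\ell(J)$. For
$P\supsetneq J$ let $P_J$ be the child of $P$ containing $J$. Put
$\varepsilon=\delta/2$ and $\eta=\varepsilon/(d+\delta)$, and fix a large integer
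$r=r(n,\alpha,\delta)$. Call $J$ \emph{good} if
$\dist(J,\partial J^{(s)})\geq2^{(1-\eta)s}\ell(J)$ for all $s\geq r$. Goodness
of the cube with indices $(k,m)$ depends only on the $\beta_j$ with $j\leq k$.
Its probability is independent of $(k,m)$, and is at least
$1-\sum_{s\geq r}2n(2^{-\eta s}+2^{-s})\geq\frac12$. If $J$ is good, $s\geq r$,
and the bounded set $E$ is disjoint from $J^{(s)}$, then (\ref{kernel}) gives
\begin{equation}\label{osc}
\operatorname{osc}_JT_\sigma\one_E\lesssim
2^{-\varepsilon s}\ell(J^{(s)})^{-d}|E|_\sigma .
\end{equation}

Let $f_I$ be the $\sigma$-average of $f$ on $I$. Let $\mathbb{E}_k^\sigma$ be
the conditional expectation onto $\mathcal{D}_k$, and put
$\bigtriangleup_J^\omega=\one_J(\mathbb{E}_{k+1}^\omega-\mathbb{E}_k^\omega)$ for
$J\in\mathcal{D}_k$. Set
\[
\xi_I\equiv f_I-f_{I^{(1)}},\qquad
a_{I,J}\equiv\bigtriangleup_J^\omega T_\sigma\one_I\in L^2(\omega).
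\]
Suppose that $Q_0$ is a dyadic cube with $|Q_0|_\sigma>0$, and that $f$ is
bounded, supported in $Q_0$ and of $\sigma$-mean zero. We put $f_I=f_{I^{(1)}}$
if $I\subset Q_0$ is $\sigma$-null. Then $\xi_I=0$ unless $I\subsetneq Q_0$, and
$\sum_I\xi_I^2|I|_\sigma=\|f\|^2$. Given a finite collection $\mathcal{G}$ of
good cubes with $J^{(r)}\subset Q_0$ and $|J|_\omega>0$, we call
\[
\mathsf{B}(f,g)\equiv\sum_{J\in\mathcal{G}}\ \sum_{I\supseteq J^{(r)}}
\xi_I\langle a_{I,J},g\rangle_\omega
\]
a \emph{nested form}. The following reduction is standard, but we include the
proof since no Poisson tails are available to us.

\begin{lemma}\label{reduction}
Suppose that every nested form for $(T,\sigma,\omega)$ or $(T^*,\omega,\sigma)$
satisfies $|\mathsf{B}(f,g)|\leq X\|f\|\|g\|+Y\|f\|_{2,1}\|g\|_{2,1}$. Then for
all bounded $f,g$ with compact support,
\[
|\langle T_\sigma f,g\rangle_\omega|\lesssim
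(X+\fC)\|f\|\|g\|+Y\|f\|_{2,1}\|g\|_{2,1}.
\]
\end{lemma}

\begin{proof}
Let $2^{-k_0}$ exceed the diameter of the union of the supports. For $k_1>k_0$,
\begin{multline*}
\langle T_\sigma\mathbb{E}_{k_1}^\sigma f,\mathbb{E}_{k_1}^\omega g\rangle_\omega
=\langle T_\sigma\mathbb{E}_{k_0}^\sigma f,\mathbb{E}_{k_0}^\omega g\rangle_\omega\\
+\sum_{k_0\leq k<k_1}\sum_{J\in\mathcal{D}_k}\Big\{
\langle T_\sigma\mathbb{E}_{k+1}^\sigma f,\bigtriangleup_J^\omega g\rangle_\omega
+\langle T^*_\omega\mathbb{E}_k^\omega g,\bigtriangleup_J^\sigma f\rangle_\sigma
\Big\}.
\end{multline*}
As $k_1\to\infty$ the left side tends to $\langle T_\sigma f,g\rangle_\omega$,
boundedly in $\beta$. The first term on the right involves at most $2^n$ cubes,
any two of which are neighbours, so it is $O(\fC\|f\|\|g\|)$. The term in braces
depends only on the $\beta_j$ with $j>k$, and so is independent of the goodness
of $J$. After averaging in $\beta$ we may therefore keep only good $J$, at the
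cost of a factor at most $2$. We estimate the sum of the first terms in braces,
in a fixed grid. The second terms are treated in the same way.

Write $\mathbb{E}_{k+1}^\sigma f=\sum\xi_I\one_I$, summed over
$\frac12\ell(J)\leq\ell(I)\leq2^{-k_0}$, where in this proof $\xi_I=f_I$ for
$I\in\mathcal{D}_{k_0}$. Then $\sum\xi_I^2|I|_\sigma\leq\|f\|^2$. We divide the
terms $\xi_I\langle T_\sigma\one_I,\bigtriangleup_J^\omega g\rangle_\omega$ into
three classes.

\textbf{The case $I\subsetneq J^{(r)}$:} Split $I$ and $J$ into cubes $Q$ and
$Q'$ of side length $\frac12\ell(J)$. We have
$|\langle T_\sigma\one_Q,\one_{Q'}\rangle_\omega|\lesssim
\fC\sqrt{|Q|_\sigma|Q'|_\omega}$. This follows from testing if $Q=Q'$, from weak
boundedness if they are neighbours, and otherwise from the size of $K$ and
$A_2^\alpha$ on $J^{(r)}$. Each $I$ is paired with boundedly many $J$ and vice
versa, so the sum is $O(\fC\|f\|\|g\|)$.

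\textbf{The case $I\cap J^{(r)}=\emptyset$:} Let $\ell(I)=2^s\ell(J)$. Take the
least $m\geq\max(r,s)$ for which the cube $I'\supseteq I$ of side length
$2^m\ell(J)$ touches $L=J^{(m)}$. Then $I'\neq L$, by minimality and because any
two children of a cube touch. Fix $m$, $s$ and the neighbours $I',L$. By
(\ref{osc}) and Cauchy--Schwarz the corresponding terms contribute at most a
constant times
\[
2^{-\varepsilon m}\frac{\sqrt{|I'|_\sigma|L|_\omega}}{\ell(L)^d}
\Big(\sum_{I}\xi_I^2|I|_\sigma\Big)^{1/2}
\Big(\sum_{J}\|\bigtriangleup_J^\omega g\|^2\Big)^{1/2}.
\]
Summing over $(I',L)$, then over $-1\leq s\leq m$ and over $m$, gives
$O(\fC\|f\|\|g\|)$.

\textbf{The case $I\supseteq J^{(r)}$:} The terms with $I\in\mathcal{D}_{k_0}$
total at most $\fT\|f\|\|g\|$. The others make up at most $2^n$ nested forms
$\mathsf{B}(\one_{Q_0}(f-f_{Q_0}),g)$ with $Q_0\in\mathcal{D}_{k_0}$. Both norms
of $\one_{Q_0}(f-f_{Q_0})$ are at most twice those of $f$.
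\end{proof}

We now fix a nested form, and all sums in $J$ run over $\mathcal{G}$. The
projections $\bigtriangleup_J^\omega$ are orthogonal, so testing gives
\begin{equation}\label{test}
\sum_{J\subset I}\|a_{I,J}\|^2\leq\fT^2|I|_\sigma .
\end{equation}
For $P=J^{(s)}$ with $s>r$, put
\[
u_{P,J}\equiv a_{P,J}-a_{P_J,J}
=\bigtriangleup_J^\omega T_\sigma\one_{P\setminus P_J},\qquad
\kappa_P\equiv\sqrt{|P|_\sigma/|P|_\omega}.
\]
Since $\ell(P)^{-d}|P|_\sigma\leq\sqrt{A_2^\alpha}\,\kappa_P$, the estimate
(\ref{osc}) yields
\begin{equation}\label{u}
|u_{P,J}|\lesssim2^{-\varepsilon s}\fC\,\kappa_P\one_J,\qquad\text{hence}\qquad
\sum_{J:J^{(s)}=P}\|u_{P,J}\|^2\lesssim4^{-\varepsilon s}\fC^2|P|_\sigma .
\end{equation}
Telescoping and Minkowski's inequality now give, for $r\leq s'\leq s$,
\begin{equation}\label{settle}
\sum_{J:J^{(s)}=I}\|a_{I,J}-a_{J^{(s')},J}\|^2\lesssim
4^{-\varepsilon s'}\fC^2|I|_\sigma .
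\end{equation}
The gain here depends on the height $s'$ alone, however large $s$ may be.

Choose an integer $m_1\geq r$ such that $2^{\varepsilon m/2}\geq2m$ and
$2^{\varepsilon m/4}\geq4/\varepsilon$ for all $m\geq m_1$, and put
$m_{k+1}=\lceil2^{\varepsilon m_k/2}\rceil$. Then
\begin{equation}\label{summable}
\sum_km_{k+1}2^{-\varepsilon m_k}\lesssim1.
\end{equation}
Let $J_k$ be the unique ancestor $J^{(s)}$ with $m_k\leq s<2m_k$ whose
generation is divisible by $m_k$. These cubes increase strictly with $k$. The
$k^{th}$ \emph{block} of $J$ is
$\mathcal{B}_k(J)\equiv\{I:J_k\subseteq I\subsetneq J_{k+1}\}$. For an integer
$N\geq1$ write $\mathsf{B}=\mathsf{B}_{\mathrm{low}}+\mathsf{B}_{\mathrm{high}}$,
where the first form contains the terms with $I\subsetneq J_{N+1}$ and the second
those with $I\supseteq J_{N+1}$.

\begin{lemma}\label{low}
We have
$|\mathsf{B}_{\mathrm{low}}(f,g)|\lesssim\fC\sqrt{N(1+\log N)}\,\|f\|\|g\|$.
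\end{lemma}

\begin{proof}
We must bound the norm of $(\sum_I\xi_Ia_{I,J})_J$ in $\ell^2(L^2(\omega))$. The
cubes $I\subsetneq J_1$ occupy fewer than $2m_1$ heights above $J$, and by
(\ref{test}) each height contributes at most $\fT\|f\|$. For $1\leq k\leq N$
write
\[
\sum_{I\in\mathcal{B}_k(J)}\xi_Ia_{I,J}=(f_{J_k}-f_{J_{k+1}})a_{J_k,J}
+\sum_{I\in\mathcal{B}_k(J)}\xi_I(a_{I,J}-a_{J_k,J}).
\]
In the last sum fix $k$ and the height $s<2m_{k+1}$ of $I$ above $J$. Then $I$
determines the generation of $J$, and hence the height $s'\geq m_k$ of $J_k$. By
(\ref{settle}) these terms have norm $O(2^{-\varepsilon m_k}\fC\|f\|)$. By
(\ref{summable}) their sum over $s$ and $k$ has norm $O(\fC\|f\|)$.

Put $w_{k,J}=\|a_{J_k,J}\|^2$. By Cauchy--Schwarz in $k$ it remains to show that
\begin{equation}\label{goal}
\sum_{k\leq N}\sum_Jw_{k,J}(f_{J_k}-f_{J_{k+1}})^2\lesssim(1+\log N)\fC^2\|f\|^2.
\end{equation}
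A cube $I$ lies in at most one block of a given $J$, and then
$w_{k,J}\leq2\|a_{I,J}\|^2+2\|a_{I,J}-a_{J_k,J}\|^2$. So (\ref{test}),
(\ref{settle}) and (\ref{summable}) give
\begin{equation}\label{flow}
\sum_{(k,J):\,I\in\mathcal{B}_k(J)}w_{k,J}\lesssim\fC^2|I|_\sigma
\qquad\text{for every }I.
\end{equation}
In particular we can ignore the terms with $|J_k|_\sigma=0$. Let $v_I$ be
$\xi_I^2$ plus the $\sigma$-weighted mean of $\xi_{I'}^2$ over the children $I'$
of $I^{(1)}$, so that $\sum_Iv_I|I|_\sigma=2\|f\|^2$. Let $\tau=1+\log N$.

Fix $k$ and a cube $L$ whose generation is divisible by $m_{k+1}$. Apply Lemma
\ref{exponential} of the appendix to the martingale $f_I-f_L$ on $L$, run for
$2m_{k+1}$ generations. We get a function $Y_{k,L}$ on $L$ such that, whenever
$J_{k+1}=L$,
\begin{equation}\label{split}
(f_{J_k}-f_L)^2\leq256\,\tau\sum_{I\in\mathcal{B}_k(J)}v_I
+\operatorname*{ess\,inf}_{J_k}Y_{k,L}^2 .
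\end{equation}
Moreover $\int_LY_{k,L}^2d\sigma\lesssim e^{-\tau}\sum\xi_I^2|I|_\sigma$, where
the sum is over the $2m_{k+1}$ generations below $L$. For fixed $k$ each $I$
occurs for at most two cubes $L$.

By (\ref{flow}), the first term on the right of (\ref{split}) contributes
$O(\tau\fC^2\|f\|^2)$ to (\ref{goal}). For the second, fix $k$, $L$ and
$\lambda>0$, and consider those $J$ with $J_{k+1}=L$ for which the infimum
exceeds $\lambda$. The maximal cubes among their $J_k$ are disjoint and lie in
$\{Y_{k,L}^2>\lambda\}$, and each of these $J$ has one of them in its $k^{th}$
block. By (\ref{flow}) the corresponding $w_{k,J}$ sum to
$O(\fC^2|\{Y_{k,L}^2>\lambda\}|_\sigma)$. Integrating in $\lambda$ and summing
over $L$ and $k$ gives $O(Ne^{-\tau}\fC^2\|f\|^2)$. This proves (\ref{goal}).
\end{proof}

\begin{lemma}\label{high}
We have
\[
|\mathsf{B}_{\mathrm{high}}(f,g)|\lesssim\fC\|f\|\|g\|
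+2^{-\varepsilon m_{N+1}/2}\,\fC\|f\|_{2,1}\|g\|_{2,1}.
\]
If $K$ vanishes unless $R_0\leq|x-y|\leq R_1$, then $\|f\|_{2,1}\|g\|_{2,1}$ can
be replaced by $(R_1/R_0)\|f\|\|g\|$.
\end{lemma}

\begin{proof}
Write $J^*=J_{N+1}$. Only those $J$ with $J^*\subset Q_0$ contribute. For
$|F|_\sigma>0$ let $\lambda_F$ be the $\sigma$-average of $|f|$ on $F$. Let
$\mathcal{F}$ be the usual principal cubes: $Q_0\in\mathcal{F}$, and if
$F\in\mathcal{F}$ then so are the maximal $F'\subset F$ with
$\lambda_{F'}>2\lambda_F$. Let $F(I)$ be the smallest member of $\mathcal{F}$
containing $I$, so that $|f_I|\leq2\lambda_{F(I)}$. The members of $\mathcal{F}$
with $2^i<\lambda_F\leq2^{i+1}$ are pairwise disjoint. Let $\mu_i$ be their total
$\sigma$-measure. The dyadic maximal operator $\mathcal{M}_\sigma$ is bounded on
$L^2(\sigma)$ and on $L^{2,1}(\sigma)$ with absolute constants, so
\begin{equation}\label{principal}
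\sum_{F\in\mathcal{F}}\lambda_F^2|F|_\sigma\lesssim\|f\|^2,\qquad
\sum_i2^i\sqrt{\mu_i}\lesssim\|f\|_{2,1}.
\end{equation}

Summation by parts gives
$\sum_{I\supseteq J^*}\xi_Ia_{I,J}=f_{J^*}a_{J^*,J}+\sum_{P\supsetneq J^*}f_Pu_{P,J}$.
With $F=F(J^*)$ this becomes
\[
f_{J^*}a_{F,J}+\sum_{J^*\subsetneq P\subseteq Q_0}c_{P,J}u_{P,J},\qquad
c_{P,J}\equiv\begin{cases}f_P-f_{J^*}&\text{if }P\subseteq F,\\
f_P&\text{if }P\supsetneq F.\end{cases}
\]
The terms $f_{J^*}a_{F,J}$ contribute $O(\fT\|f\|\|g\|)$, by (\ref{test}) and
(\ref{principal}). By (\ref{u}) the others contribute at most a constant times
\[
\fC\sum_{s>m_{N+1}}2^{-\varepsilon s}S_s,\qquad
S_s\equiv\sum_{J:\,J^*\subsetneq P=J^{(s)}\subseteq Q_0}
\kappa_P|c_{P,J}|\,\|\bigtriangleup_J^\omega g\|_{L^1(\omega)},
\]
where terms with $u_{P,J}=0$ are omitted. For the first assertion it suffices to
prove $S_s\lesssim s\|f\|_{2,1}\|g\|_{2,1}$. We use two bounds,
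\begin{equation}\label{c}
|c_{P,J}|\leq4\lambda_{F(P)},\qquad
|c_{P,J}|\leq\sum_{J^*\subseteq I\subsetneq P}e_I,
\end{equation}
where $e_I=|\xi_I|+\lambda_I$ for $I\in\mathcal{F}$, and $e_I=|\xi_I|$ otherwise.
The second holds for $P\supsetneq F$ because
$|f_P|\leq2\lambda_{F(P)}<\lambda_F$. By (\ref{principal}),
$\sum e_I^2|I|_\sigma\lesssim\|f\|^2$.

\textbf{Terms for which the ratio $\kappa$ does not drop:} Suppose that
$\kappa_I>\kappa_P/4$ whenever $J^*\subseteq I\subsetneq P$. Then
$\kappa_P|c_{P,J}|\leq4\sum_I\kappa_Ie_I$. For each height $i<s$, Cauchy--Schwarz
gives
\[
\sum_I\kappa_Ie_I\sum_{J:J^{(i)}=I}\|\bigtriangleup_J^\omega g\|_{L^1(\omega)}
\leq\sum_Ie_I\sqrt{|I|_\sigma}\Big(\sum_{J:J^{(i)}=I}
\|\bigtriangleup_J^\omega g\|^2\Big)^{1/2}\lesssim\|f\|\|g\|.
\]
So these terms contribute $O(s\|f\|\|g\|)$ to $S_s$.

\textbf{Terms for which the ratio drops:} Here we count crossings, as in Dubins'
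inequality \cite{Dub}. Fix $G\in\mathcal{F}$ and $j\in\mathbb{Z}$, and consider
only cubes of positive $\omega$-measure. Put $\mathcal{R}_0=\{G\}$. For $q\geq1$
let $\mathcal{S}_q$ consist of the maximal cubes with $\kappa>2^j$ contained in
members of $\mathcal{R}_{q-1}$. Let $\mathcal{R}_q$ consist of the maximal cubes
with $\kappa\leq2^{j-1}$ contained in members of $\mathcal{S}_q$. Then
$|\bigcup\mathcal{S}_1|_\omega\leq4^{-j}|G|_\sigma$, and for $q\geq1$,
\[
\big|\textstyle\bigcup\mathcal{S}_{q+1}\big|_\omega
\leq4^{-j}\big|\bigcup\mathcal{R}_q\big|_\sigma
\leq\frac14\big|\bigcup\mathcal{R}_q\big|_\omega
\leq\frac14\big|\bigcup\mathcal{S}_q\big|_\omega .
\]
Hence $E_{G,j,q}\equiv\bigcup\mathcal{R}_q$ has $\omega$-measure at most
$4^{1-j-q}|G|_\sigma$.

Take a remaining term with $F(P)=G$ and $2^j<\kappa_P\leq2^{j+1}$. There is a
largest $I$ with $J\subseteq I\subsetneq P$ and $\kappa_I\leq2^{j-1}$. It belongs
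to some $\mathcal{R}_q$ with $q\geq1$, since the last selected cube containing
$P$ is in some $\mathcal{S}_q$. For a given $I$ the cubes $J$ that arise lie in
at most $s$ generations, so the norms
$\|\bigtriangleup_J^\omega g\|_{L^1(\omega)}$ sum to at most
$2s\int_I|g|\,d\omega$. By the first bound in (\ref{c}), the remaining terms
contribute at most a constant times
\[
s\sum_{G,j,q}\lambda_G2^j\int_{E_{G,j,q}}|g|\,d\omega
\lesssim s\sum_{i,q}2^i\sum_j2^j\int_0^{4^{1-j-q}\mu_i}g^*(t)\,dt.
\]
Since $\sum_{j:4^{-j}b>t}2^j\leq2\sqrt{b/t}$, the sum in $j$ is
$O(2^{-q}\sqrt{\mu_i}\,\|g\|_{2,1})$. Now (\ref{principal}) gives the bound
$O(s\|f\|_{2,1}\|g\|_{2,1})$.

\textbf{The truncated case:} If $u_{P,J}\neq0$, then $\sqrt n\,\ell(P)\geq R_0$
and $\ell(J)\leq\dist(J,\partial P_J)\leq R_1$. So for fixed $s$ the cubes $P$
lie in $O(s+\log(R_1/R_0))$ generations. One generation contributes to $S_s$ at
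most
\[
8\sum_P\lambda_{F(P)}\kappa_P\int_P|g|\,d\omega
\leq8\Big(\sum_P\lambda_{F(P)}^2|P|_\sigma\Big)^{1/2}\|g\|
\leq8\|\mathcal{M}_\sigma f\|\,\|g\|.
\]
Thus $S_s\lesssim s(R_1/R_0)\|f\|\|g\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Lambda$ be the argument of $\Psi$ in either assertion. Lemmas
\ref{reduction}, \ref{low} and \ref{high} give, for every $N\geq1$,
\[
|\langle T_\sigma f,g\rangle_\omega|\lesssim\fC\Big(\sqrt{N(1+\log N)}
+2^{-\varepsilon m_{N+1}/2}\Lambda\Big)\|f\|\|g\|.
\]
The numbers $y_k=\varepsilon m_k/4$ satisfy $y_1\geq1$ and
$y_{k+1}\geq\frac\varepsilon44^{y_k}\geq2^{y_k}$. So if $N=2+\log^*\Lambda$, then
$\Lambda\leq y_{N+1}\leq2^{\varepsilon m_{N+1}/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $M$ point masses, the triangle inequality and Cauchy--Schwarz give
$\|f\|_{2,1}\leq2\sqrt M\|f\|$. This proves (1).

By duality and the nesting of Lorentz spaces, (2) follows if
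$\langle T_\sigma f,g\rangle_\omega$ is bounded on $L^{2,p}\times L^{2,p}$ for
each $1\leq p<2$. Put $f_i=f\one_{\{2^i<|f|\leq2^{i+1}\}}$. Then
$\|f_i\|_{2,1}\leq4\|f_i\|$ and $\sum_i\|f_i\|^p\leq C_p\|f\|_{L^{2,p}}^p$, and we
normalize so that $\sum_i\|f_i\|^p\leq1$. For $j\geq0$ let $f^{(j)}$ be the sum
of those $f_i$ with $2^{-j-1}<\|f_i\|\leq2^{-j}$. There are at most $2^{(j+1)p}$
of them, so
\[
\|f^{(j)}\|\leq2\cdot2^{-j(1-p/2)},\qquad
\|f^{(j)}\|_{2,1}\leq2^{j+3}\|f^{(j)}\|.
\]
Decompose $g$ likewise. Theorem \ref{main} bounds the form by a constant times
$\fC\sum_{j,k\geq0}\Psi(2^{j+k+6})2^{-(j+k)(1-p/2)}$, and this series converges.
\end{proof}

\section{Failure of the $T1$ theorem}

We prove Theorem \ref{sharp} by first making the extremal choice of the
coefficients $a_{I,J}$ on an abstract tree, and then realizing it by a kernel.
All trees are finite and rooted, and each node is a leaf or has two children. We
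write $J\subseteq I$ if $J$ is $I$ or a descendant of $I$. Given masses on the
leaves, the notations $I_J$, $f_I$ and $\xi_I=\xi_I(f)$ have the same meaning as
before, with $\xi_I=f_I$ at the root. The next lemma is proved in the appendix.

\begin{lemma}\label{tree}
For every large integer $N$ there are a tree with a probability measure $\mu$ on
its leaves, a function $f$ on the leaves with $|f|=1$, a set of non-leaf nodes
$J$ called \emph{receivers}, numbers $b_{I,J}\in[0,1]$ for $I\supseteq J$, and a
\emph{rank} $\rho(I)\in\{1,\dots,2N+1\}$ for each non-leaf node, such that:
\begin{enumerate}
\item[(a)] $\sum_{J\subseteq I}\mu(J)b_{I,J}^2\leq5\mu(I)$ for all $I$;
\item[(b)] $\sum_J\mu(J)\big(\sum_{I\supseteq J}\xi_Ib_{I,J}\big)^2\gtrsim N\log N$;
\item[(c)] if $I\supsetneq J$ and $b_{I,J}\neq b_{I_J,J}$, then
$\rho(I')<\rho(I)$ whenever $J\subseteq I'\subsetneq I$;
\item[(d)] the depth is at most $D\equiv N^{9N}$, and each child has at least
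$\frac12N^{-2}$ times the mass of its parent.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{sharp}]
A standard kernel can only produce small changes in $b_{I,J}$ from one
generation to the next. So we first spread each change over many generations.

\textbf{Construction of the delays:} Put $M_0=16D^2$ and
$M_\rho=\lceil\exp(C_1DM_{\rho-1})\rceil$, where $C_1=C_1(n,\alpha,\delta)$ is
chosen below. Working down from the root, replace each non-leaf node $I$, of rank
$\rho$ say, by the following subtree, called a \emph{delay}. Its top is a node of
type $W_{M_\rho}$. For $i\geq2$, a node $P$ of type $W_i$ has two children: a
\emph{copy} of $I$, with the fraction $1/i$ of its mass, and a node $P^+$ with
the rest. The node $P^+$ has two children of type $W_{i-1}$ and of equal mass. A
node of type $W_1$ is itself a copy of $I$. Below every copy of $I$ we attach the
two children of $I$, with their original mass fractions, and treat them in turn.
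Call the resulting probability measure $\sigma$.

For each $i$, the copies arising at type $W_i$ carry the fraction $1/M_\rho$ of
the mass of the delay. Call a copy \emph{late} if $i\leq\sqrt{M_\rho}$. The late
copies carry a fraction at most $1/(4D)$. The receivers of the new tree are those
copies of old receivers that are not contained in a late copy. By (d), the
retained copies of an old receiver $J$ have total mass at least $\frac12\mu(J)$.

Let $\widetilde J$ be a retained copy of $J$, and let $P\supseteq\widetilde J$
belong to a delay for $I$. Put $b_{P,\widetilde J}=b_{I,J}$ if $P$ is not a copy
of $I$. If $P$ is a copy of $I$, put $b_{P,\widetilde J}=b_{I_J,J}$ when
$I\neq J$, and $b_{P,\widetilde J}=0$ when $I=J$. Transfer $f$ to the new leaves.
Its averages are constant on each delay, so (b) persists. So does (a): a node of
a delay that is not a copy is a disjoint union of copies, and for a copy we apply
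(a) to the two children. From now on we work in the new tree and drop the tildes.

Call $(P,J)$ a \emph{switch} if $J$ is a receiver, $P\supsetneq J$ and
$b_{P,J}\neq b_{P_J,J}$. Then $P$ is of type $W_i$ in a delay of some rank
$\rho=\rho(P)$, and $P_J$ is a copy that is not late. By (c), all further delays
between $P$ and $J$ have smaller rank. So the switches for a given $J$ have
distinct ranks, and if $s$ is the number of edges from $P$ to $J$, then
\begin{equation}\label{switch}
s\leq3DM_{\rho-1},\qquad|J|_\sigma\leq M_\rho^{-1/2}|P|_\sigma,\qquad
|P^+|_\sigma\geq\tfrac12|P|_\sigma .
\end{equation}
Note also that the mass is at least halved along any three consecutive edges.

\textbf{Construction of the measures:} Fix $0<c\leq\frac1{10}$ with
$c^d\leq\frac14$. Realize each node $P$ as a closed interval on the first
coordinate axis, with its two children $P'$ at its two ends and
\[
\ell(P')=c\,\ell(P)\big(|P'|_\sigma/|P|_\sigma\big)^{1/(2d)}.
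\]
Scale so that the shortest interval has length $2$. Put the $\sigma$-mass of each
leaf at its midpoint. Let $\omega$ have the mass
$\omega_J=\ell(J)^{2d}/|J|_\sigma$ at the midpoint $x_J$ of each receiver $J$.
The quantity $\ell(P)^{2d}/|P|_\sigma$ is multiplied by $c^{2d}$ along each edge.
Hence
\begin{equation}\label{geometry}
|P|_\sigma|P|_\omega\leq2\ell(P)^{2d},\qquad
\sum_{P'\subseteq P}\ell(P')^d\leq2\ell(P)^d .
\end{equation}

The two children and the midpoint of $P$ are at mutual distances at least
$0.4\,\ell(P)$. Suppose a cube $Q$ contains an atom of one of the measures, and
let $P_0$ be the smallest node containing all the atoms in $Q$. Either
$\ell(Q)\geq0.4\,\ell(P_0)$, or the midpoint of $P_0$ is the only atom in $Q$. In
both cases an atom $y$ of the other measure satisfies
$\ell(Q)+|y-c_Q|\gtrsim\ell(P)$, where $P$ is the smallest node containing $P_0$
and $y$. So the expressions defining $\mathcal{A}_2^\alpha$ and
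$\mathcal{A}_2^{\alpha,*}$ are at most constant multiples of
\[
|P_0|_\omega\sum_{P\supseteq P_0}\frac{|P|_\sigma}{\ell(P)^{2d}}
\qquad\text{and}\qquad
|P_0|_\sigma\sum_{P\supseteq P_0}\frac{2}{|P|_\sigma}
\]
respectively. Both series are dominated by geometric ones, and we obtain
$\mathcal{A}_2^\alpha+\mathcal{A}_2^{\alpha,*}\lesssim1$.

\textbf{Construction of the kernel:} Put
\begin{gather*}
\psi_J(x)=\Big(1-\frac{10|x-x_J|}{\ell(J)}\Big)_+,\qquad
\chi_P(y)=\Big(1-\frac{10\dist(y,P^+)}{\ell(P)}\Big)_+,\\
K(x,y)=\sum_{\text{switches }(P,J)}k_{P,J}\psi_J(x)\chi_P(y),\qquad
k_{P,J}=\frac{|J|_\sigma(b_{P,J}-b_{P_J,J})}{|P^+|_\sigma\,\ell(J)^d}.
\end{gather*}
We have $\ell(J)/\ell(P)=c^s(|J|_\sigma/|P|_\sigma)^{1/(2d)}$, so (\ref{switch})
gives
\begin{equation}\label{small}
|k_{P,J}|\frac{\ell(P)^{d+\delta}}{\ell(J)^\delta}
\leq2c^{-s(d+\delta)}\Big(\frac{|J|_\sigma}{|P|_\sigma}\Big)^{\frac{d-\delta}{2d}}
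\leq2c^{-3(d+\delta)DM_{\rho-1}}M_\rho^{-\frac{d-\delta}{4d}}\leq2^{-\rho},
\end{equation}
provided $C_1$ is large. This is the only use of the hypothesis $\delta<d$.

The $\psi_J$ have disjoint supports, and
$\frac12\ell(P)\leq|x-y|\leq2\ell(P)$ on the support of $\psi_J(x)\chi_P(y)$.
Lengths drop by a factor of at least $10$ along each edge, so at most one term of
$K$ is nonzero at any point. The $\delta$-H\"older seminorms of $\psi_J$ and
$\chi_P$ are $O(\ell(J)^{-\delta})$ and $O(\ell(P)^{-\delta})$. Thus
(\ref{small}) shows that a fixed multiple of $K$ is $\delta$-standard.

On the atoms of $\sigma$ we have $\chi_P=\one_{P^+}$. So for any function $\phi$,
\[
\sqrt{\omega_J}\,T_\sigma\phi(x_J)
=\sqrt{|J|_\sigma}\sum_P(b_{P,J}-b_{P_J,J})\,\phi_{P^+}.
\]
Write $\phi_{P^+}=\phi_P+\xi_{P^+}(\phi)$, sum by parts and use $b_{J,J}=0$. This
gives
\begin{equation}\label{formula}
\sqrt{\omega_J}\,T_\sigma\phi(x_J)
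=\sqrt{|J|_\sigma}\sum_{I\supseteq J}\xi_I(\phi)b_{I,J}
+\sqrt{\omega_J}\sum_Pk_{P,J}|P^+|_\sigma\,\xi_{P^+}(\phi).
\end{equation}
For $\phi=f$ the last sum vanishes, and (b) gives
\begin{equation}\label{lower}
\|T_\sigma f\|_{L^2(\omega)}^2\gtrsim N\log N.
\end{equation}

\textbf{The forward testing condition:} We show that
$\|T_\sigma\one_Q\|_{L^2(\omega)}^2\lesssim|Q|_\sigma$ for every interval $Q$ of
the axis, and hence for every cube. This controls both $\fT$ and $\mathcal{WBP}$.
Take $\phi=\one_Q$ in (\ref{formula}). Since the switches for $J$ have distinct
ranks, Cauchy--Schwarz with (\ref{small}) and (\ref{geometry}) bounds the squared
$\ell^2$ norm of the last term by
\[
\sum_P|P|_\omega\,\ell(P)^{-2d}|P^+|_\sigma^2\,\xi_{P^+}(\phi)^2
\leq2\|\phi\|^2=2|Q|_\sigma .
\]
The other term is $\sum_I\xi_I(\phi)\mathbf{b}_I$, where the vector
$\mathbf{b}_I=(\sqrt{|J|_\sigma}\,b_{I,J})_J$ is supported on $\{J\subseteq I\}$,
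and $\|\mathbf{b}_I\|^2\leq5|I|_\sigma$ by (a).

Call $P$ \emph{cut} if $0<\phi_P<1$. A cut node contains an endpoint of $Q$, so
the cut nodes lie on two chains starting at the root. Apart from the root, only
children of cut nodes have $\xi_I(\phi)\neq0$. Those that are not themselves cut
are pairwise disjoint, so they contribute a vector of squared norm at most
$5\|\phi\|^2$. Along a chain $P_0\supset P_1\supset\cdots$ from the root, put
$\sigma_i=|P_i|_\sigma$ and $q_i=|Q\cap P_i|_\sigma\leq\min(q_0,\sigma_i)$. The
root has $|\xi_{P_0}(\phi)|\sqrt{\sigma_0}\leq\sqrt{q_0}$, and for $i\geq1$,
\begin{align*}
|\xi_{P_i}(\phi)|\sqrt{\sigma_i}
&\leq\frac{q_{i-1}-q_i}{\sqrt{\sigma_{i-1}}}
+q_i\sqrt{\sigma_i}\Big(\frac1{\sigma_i}-\frac1{\sigma_{i-1}}\Big)\\
&\leq2(\sqrt{q_{i-1}}-\sqrt{q_i})
+\int_{\sigma_i}^{\sigma_{i-1}}\min(q_0,t)\,t^{-3/2}dt .
\end{align*}
The sum over $i\geq1$ is at most $6\sqrt{q_0}=6\sqrt{|Q|_\sigma}$, as required.

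\textbf{The dual testing condition:} Let $\Sigma_P$ be the set of $x_J$ for which
$(P,J)$ is a switch, and put $z_P=2^{-\rho(P)}\ell(P)^{-d}|Q\cap\Sigma_P|_\omega$.
By (\ref{small}), $|T^*_\omega\one_Q|\leq\sum_Pz_P\one_P$ on the atoms of
$\sigma$. By (\ref{geometry}), $z_P|P|_\sigma\leq2\ell(P)^d$. Hence
\[
\|T_\omega^*\one_Q\|_{L^2(\sigma)}^2
\leq2\sum_Pz_P\sum_{P'\subseteq P}z_{P'}|P'|_\sigma
\leq8\sum_P2^{-\rho(P)}|Q\cap\Sigma_P|_\omega\leq8|Q|_\omega ,
\]
where the last step again uses that the ranks are distinct.

\textbf{The size of the example:} Put $M_*=M_{2N+1}$. The tree has depth at most
$2DM_*$, and each child has at least the fraction $1/M_*$ of the mass of its
parent. So for large $N$, the number of nodes and twice the length of the root
are at most $2^{M_*^3}$. The numbers $t_\rho=8C_1DM_\rho$ satisfy
$t_\rho\leq2^{t_{\rho-1}}$, and therefore
$\log^*(2^{M_*^3})\leq2N+\log^*N+O(1)\leq3N$. Given a large $M$, take
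$N=\lfloor(\log^*M-1)/3\rfloor$. Then $2^{M_*^3}<M$ and
$N\log N\approx\Psi(M)^2$, so (\ref{lower}) proves the first assertion.

For the second, take the examples $(K_N,\sigma_N,\omega_N)$ for all large $N$,
translate them far apart, and add them. The kernel remains a fixed multiple of a
$\delta$-standard one. The operator is a direct sum, so the testing estimates
persist. In $\mathcal{A}_2^\alpha$ and $\mathcal{A}_2^{\alpha,*}$, a new term
arises from two different examples or from a cube that meets more than one. It is
bounded by a product of total masses divided by the power $2d$ of a separation,
and we choose the separations so large that these bounds are summable. The
function $f$ of the $N^{th}$ example has $\|f\|_{2,1}=2$ and satisfies
(\ref{lower}).
\end{proof}

\begin{remark}
The examples satisfy the testing conditions uniformly in truncations. Indeed, the
terms of $K$ with $\ell(P)\leq t$ give the direct sum of the restrictions of $T$
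to the maximal nodes $P$ of length at most $t$, and $Q\cap P$ is again an
interval. A truncation of $K$ equals the difference of two such parts, up to
kernels dominated by $Ct^{-d}\one_{\{|x-y|\leq Ct\}}$, and these are controlled
by $A_2^\alpha$.
\end{remark}

\begin{remark}
Inequality (\ref{small}) holds with any exponent less than $n-\alpha$ in place of
$\delta$. With smooth $\psi_J$ and $\chi_P$ we thus obtain examples of any order
of smoothness below $n-\alpha$. When $n-\alpha>1$ this includes kernels with a
H\"older continuous gradient, as in Theorem \ref{side}. Our kernels are not
elliptic. For a particular operator such as the Riesz transform, we claim only
the upper bounds of Theorem \ref{main} and Corollary \ref{cor}.
\end{remark}

\section{Appendix}

The first lemma is an exponential good-$\lambda$ estimate in the manner of Chang,
Wilson and Wolff \cite{ChWiWo}. Since the measures are not doubling, we use both
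quadratic variations, as in Delyon \cite{Del}.

\begin{lemma}\label{exponential}
Let $X_0=0,X_1,\dots,X_m$ be a square integrable martingale with differences
$\xi_t$, and put $V_t=\sum_{j\leq t}(\xi_j^2+\mathbb{E}_{j-1}\xi_j^2)$. For each
$\tau\geq1$ there is a random variable $Y$ with
$\mathbb{E}Y^2\lesssim e^{-\tau}\mathbb{E}X_m^2$ and
$X_t^2\leq256\,\tau V_t+Y^2$ for all $t$.
\end{lemma}

\begin{proof}
Let $Y$ be the largest $|X_t|$ with $X_t^2>256\,\tau V_t$, or $0$ if there is
none. The inequality $e^{x-x^2}\leq1+x+x^2$, valid for all real $x$, shows that
$\exp(\theta X_t-\theta^2V_t)$ is a supermartingale for each real $\theta$.

Suppose that $2\lambda<Y\leq4\lambda$. Then for some $t$ we have $|X_t|>2\lambda$
and $V_t\leq\lambda^2/(16\tau)$. Let $S\leq t$ be the first time that
$|X_S|>\lambda$. Since $|\xi_S|\leq\sqrt{V_t}\leq\lambda/4$, we get
$|X_t-X_S|\geq\lambda/2$. So for one of the values $\theta=\pm4\tau/\lambda$,
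\[
\theta(X_t-X_S)-\theta^2(V_t-V_S)\geq\tau .
\]
The maximal inequality for nonnegative supermartingales, applied from time $S$,
gives
$\mathbb{P}(2\lambda<Y\leq4\lambda)\leq2e^{-\tau}\mathbb{P}(\max_t|X_t|>\lambda)$.
Multiply by $16\lambda^2$, sum over $\lambda\in2^{\mathbb{Z}}$, and use Doob's
inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tree}]
We describe the martingale $f_I$ as the fortune of a gambler. Let $\tau$ be the
least positive even integer with $N\tau2^{-\tau}\leq1$. Then
$N\tau2^{-\tau}\geq\frac14$ and $\tau\approx\log N$. Put $h=N^{-3}$.

\textbf{Construction of one game:} In a \emph{round} the gambler tosses fair
coins with stake $h$, gaining $h$ on heads and losing $h$ on tails, until the
first tail or the $\tau^{th}$ head. The $i^{th}$ of these tosses has \emph{type}
$i$. After $\tau$ heads the round ends with one \emph{bonus} toss, with stake
$2^{\tau/2}h$. For large $N$ a round changes the fortune by at most $N^{-2}$.

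In a \emph{game} the gambler starts with fortune $X=0$. A new round begins
whenever $|X|<1-2N^{-2}$ and fewer than $N^8$ rounds have been played. Otherwise
a \emph{closing step} moves the fortune to $\pm1$, with probabilities
$(1\pm X)/2\geq\frac12N^{-2}$. The fortune is a martingale, so the outcome of a
game is a fair coin.

By a toss $\nu$ we mean a history of the game at which a coin is tossed. Let
$h_\nu$ be its stake, and put $\pi(\nu)=\mathbb{P}(\nu)h_\nu^2$. The total
variance of the game is $1$, and each round begins with a toss of variance
$N^{-6}$. So $N^8$ rounds are played with probability at most $N^{-2}$. The
closing step thus has variance $\mathbb{E}(1-X^2)\leq5N^{-2}$, and the total mass
of $\pi$ satisfies $1-\frac1N\leq\|\pi\|\leq1$.

Within each round, the toss of type $i$ and the bonus toss have $\pi$-masses in
the ratio $2^{1-i}:1$. Define the \emph{cost} $\gamma(\nu)=2^{i-\tau}$ for type
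$i$, and $\gamma(\nu)=0$ for a bonus toss. Then $\overline\pi=\pi/\|\pi\|$
satisfies
\begin{equation}\label{cost}
\overline\pi(\text{bonus})=\frac1{3-2^{1-\tau}}\geq\frac13,\qquad
\int\gamma\,d\overline\pi=\frac{\tau2^{1-\tau}}{3-2^{1-\tau}}\leq\frac1N .
\end{equation}

\textbf{Construction of the tree:} A game of level $0$ is a single toss with
stake $1$. A game of level $k$ is a game in which each toss $\nu$ is replaced by
an independent game of level $k-1$, scaled by $h_\nu$. Our tree is the tree of
histories of a game of level $N$. The mass $\mu(I)$ is the probability of the
history $I$, and $f$ is the final fortune. A game has at most $N^9$ steps, so (d)
holds.

The receivers are the nodes at which a game of level $0$ starts. A receiver $J$
has an \emph{address} $(\nu_N,\dots,\nu_1)$, where $\nu_k$ is the toss of the
current level $k$ game that is being played at $J$. Put
$\theta_k(J)=\prod_{j\geq k}h_{\nu_j}$, which is the scale of the current game of
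level $k-1$. By independence, the sum of $\mu(J)\theta_1(J)^2$ over the receivers
with a given address is $\prod_k\pi(\nu_k)$. In the same way, for a game of level
$k-1$ that starts at the node $A$,
\begin{equation}\label{variance}
\sum_{J\text{ in this game}}\mu(J)\frac{\theta_1(J)^2}{\theta_k(J)^2}
=\|\pi\|^{k-1}\mu(A)\leq\mu(A).
\end{equation}

Call $k$ \emph{active} for $J$ if $\nu_k$ is a bonus toss and
$\sum_{j>k}\gamma(\nu_j)\leq4$. In this case let $S_k$ be the ancestor of $J$ at
which the round containing $\nu_k$ starts. Let $A_k$ be the ancestor at which the
game replacing $\nu_k$ starts. Define
\[
b_{I,J}=\theta_1(J)/\theta_k(J)\qquad\text{for }A_k\subseteq I\subsetneq S_k,
\quad k\text{ active},
\]
and $b_{I,J}=0$ for all other $I$. These ranges of $I$ are disjoint, because
$S_{k'}\subseteq A_k$ for $k'<k$.

\textbf{Proof of (a):} We may assume that $I$ is not the root. Let $\nu_k^I$ be
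the toss of the level $k$ game during which the step leading to $I$ is made, when
there is one. Suppose that $I$ lies in the $k^{th}$ range of $J$. Then $\nu_k^I$
has some type $i$, and $J$ lies in the game replacing the bonus toss of the same
round. Also $\nu_j=\nu_j^I$ for $j>k$. Given $I$, that bonus toss is reached with
probability at most $2^{i-\tau}=\gamma(\nu_k^I)$. By (\ref{variance}), these
receivers contribute at most $\gamma(\nu_k^I)\mu(I)$. They contribute nothing
unless $\sum_{j>k}\gamma(\nu_j^I)\leq4$. Since $\gamma\leq1$, the sum over $k$ is
at most $5\mu(I)$.

\textbf{Proof of (b):} Between $S_k$ and $A_k$ the gambler wins $\tau$ times,
each time the amount $2^{-\tau/2}\theta_k(J)$. Hence
\[
\sum_{I\supseteq J}\xi_Ib_{I,J}
=\tau2^{-\tau/2}\theta_1(J)\cdot\#\{k\text{ active for }J\}.
\]
By (\ref{cost}), Markov's inequality and the law of large numbers, the addresses
with total cost at most $4$ and at least $N/4$ bonus tosses have
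$\overline\pi^{\otimes N}$-measure at least $\frac12$. For such an address every
bonus toss is active. So the sum in (b) is at least
$\frac12\|\pi\|^N\tau^22^{-\tau}(N/4)^2\gtrsim N\tau$.

\textbf{Proof of (c):} Let $\rho(I)$ be the largest of the following numbers:
$1$; $2k$, if a round of a level $k$ game starts at $I$; and $2k+1$, if a game of
level $k$ starts at $I$. If $b_{I,J}\neq b_{I_J,J}$, then $I=S_k$ or $I=A_k$ for
some active $k$. We have $\rho(S_k)\geq2k$, while the nodes
$J\subseteq I'\subsetneq S_k$ are interior to a round of level $k$, and so have
rank at most $2k-1$. We have $\rho(A_k)\geq2k-1$, while the nodes
$J\subseteq I'\subsetneq A_k$ exist only for $k\geq2$, are interior to a game of
level $k-1$, and so have rank at most $2k-2$.
\end{proof}

\end{document}
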